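\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\newcommand{\cm}{\mathcal M}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\ce}{\mathcal E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Self-similarity of forward tangent flows in Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that when a mean curvature flow of hypersurfaces passes through a singularity modelled on a multiplicity-one asymptotically conical shrinker, every forward tangent flow is self-expanding. This holds in all dimensions and for every unit-regular continuation of the flow. For almost regular flows in $\R^3$ the expanders are smooth, and the singularity is isolated in space-time. In any codimension we prove that a smooth forward tangent flow at a conical singularity is unique, provided the initial surface approaches its cone at the rate $|\log r|^{-\beta}$ with $\beta>2$. The same results hold for blow-downs of flows with a conical end. The proofs combine a truncated form of Ilmanen's expander monotonicity with the {\L}ojasiewicz--Simon inequality.
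\end{abstract}

\maketitle

\section{Introduction}

We consider integral $n$-Brakke flows $\cm=(\mu_t)$ in $\R^{n+k}$, in the sense of \cite{Ilm94}, always with bounded area ratios. Put $\cd_\lambda(x,t)=(\lambda x,\lambda^2t)$. A tangent flow at a space-time point $X_0$ is a limit of $\cd_{\lambda_i}(\cm-X_0)$ with $\lambda_i\to\infty$. If the flow goes on after $X_0$, this limit has a \emph{backward} part, $t<0$, and a \emph{forward} part, $t>0$.

The backward part is self-shrinking by Huisken's monotonicity formula \cite{Hui90}. Since \cite{AIC95,Ilm95} the expected picture has been that the forward part is \emph{self-expanding}, that is, $\mu_t$ is the dilate of $\mu_1$ by the factor $\sqrt t$. Then $\mu_1$ is an \emph{expander}, a varifold with
$$\vec H=\frac{x^\perp}{2}.$$
We confirm this picture at conical singularities. An expander will be called \emph{smooth} if it is a smooth properly embedded surface with multiplicity one.

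Let $\cc$ be the cone, without its vertex, over a closed embedded $(n-1)$-dimensional submanifold of the unit sphere, and let $r=|x|$ on $\cc$. We call a flow \emph{conical over} an interval $I\subset(0,\infty)$ if in a region $\{|x|\in I,\ 0<t\le\delta|x|^2\}$ it is the multiplicity-one graph of a normal section $U$ over $\cc$ which is smooth up to $t=0$ and satisfies
\begin{equation}\label{eq:con}
|\nabla^m\partial_t^lU|\le\Lambda_{m+2l}\,r^{1-m-2l}\qquad(m,l\ge0).
\end{equation}
With $U_0=U(\cdot,0)$ we set
$$\omega(r)=\sup_{|x|=r}\frac{|U_0|}{r},\qquad a(r)=\sup_{|x|=r}\frac{|r\partial_rU_0-U_0|}{r}.$$

The flow \emph{starts from a conical singularity} if it is conical over some $(0,r_0)$ and $\omega(r)\to0$ as $r\to0$. Its tangent flows are then the limits of $\cd_\lambda\cm$, for $t>0$, as $\lambda\to\infty$. The flow \emph{has a conical end} if it is conical over some $(r_0,\infty)$ and $\omega(r)\to0$ as $r\to\infty$. In that case we take $\lambda\to0$. These conditions are what pseudolocality \cite{INS19} provides for initial surfaces smoothly asymptotic to $\cc$. They place no restriction on the flow inside the parabola $|x|^2<t/\delta$.

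\begin{theorem}\label{thm:main}
Let $\cm$ start from a conical singularity, or have a conical end. Assume one of the following.
\begin{itemize}
\item[i)] For some $\alpha>0$ the integral of $a(\ell)^2\,d\ell/\ell$ over $(0,r)$, respectively over $(r,\infty)$, is $O(|\log r|^{-1-\alpha})$.
\item[ii)] Those tangent flows which are self-expanding are smooth.
\item[iii)] $\omega(r)=O(|\log r|^{-\beta})$ for some $\beta>2$.
\end{itemize}
Then every tangent flow is self-expanding, and the expanders which occur form a compact connected set. In case iii), if one of them is a smooth expander $\Sigma$, then the tangent flow is unique, and the time slices, dilated by $t^{-1/2}$, converge smoothly to $\Sigma$ on compact sets.
\end{theorem}

Case ii) requires no rate of convergence to the cone. We will see that the condition in i) holds at the singularities which a flow creates by itself from an asymptotically conical shrinker. Recall that a flow is \emph{unit-regular} if it is smooth in a space-time neighbourhood of each point of Gaussian density one.

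\begin{corollary}\label{cor:all}
Let $\cm$ be a unit-regular integral $n$-Brakke flow in $\R^{n+1}$, defined before and after $X_0$. If one backward tangent flow at $X_0$ is a smooth asymptotically conical shrinker with multiplicity one, then every forward tangent flow at $X_0$ is self-expanding.
\end{corollary}

For surfaces in $\R^3$ we use the \emph{almost regular} flows of Bamler and Kleiner \cite{BK23}. These are unit-regular and smooth at almost every time. They include the innermost and outermost flows of a closed embedded surface. A singular point is \emph{nongeneric} if its backward tangent flows are not round spheres or cylinders.

\begin{corollary}\label{cor:R3}
Let $\cm$ be a bounded almost regular flow in $\R^3$ starting from a closed embedded surface, defined before and after $X_0=(x_0,t_0)$. Assume that the backward tangent flow at $X_0$ is unique. Then every forward tangent flow at $X_0$ is generated by a smooth, possibly empty, expander, and $X_0$ is not a limit of other nongeneric singular points.

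If the backward tangent flow is asymptotically conical, then $\cm$ is smooth in a punctured space-time neighbourhood of $X_0$, where
$$|A|\le C\big(|x-x_0|+|t-t_0|^{1/2}\big)^{-1}.$$
\end{corollary}

The backward tangent flow is known to be unique if it is compact \cite{Sch14}, a cylinder \cite{CM15}, or asymptotically conical \cite{CS21}. The recent preprint \cite{OAI26} proves uniqueness at every point of the first singular time in $\R^3$; our proofs do not depend on it.

Convergence to an expander was proved for entire graphs by Ecker and Huisken \cite{EH89} and Stavrou \cite{Sta98}. The weighted area $\int e^{|x|^2/4}$, which is formally monotone, appears in \cite{Ilm95}. Its renormalisation, the relative expander entropy, was developed by Deruelle and Schulze \cite{DS20} and by Bernstein and Wang \cite{BW22}. The latter showed that forward tangent flows are self-expanding for hypersurface flows which start \emph{exactly} on a cone and are trapped between two expanders. For a general conical singularity, Chodosh, Daniels-Holgate and Schulze \cite{CDS24} proved that the \emph{innermost and outermost} flows are modelled on expanders when $2\le n\le6$. These are the closest results we know of.

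For other flows it does not suffice to observe that a forward tangent flow starts on a cone, since flows out of a cone need not be self-similar \cite{BCW24}. Likewise, in \cite[Theorem 1.9]{BK23} the nongeneric singularities of a general almost regular flow are shown to be isolated only backwards in time. The strict decrease of genus, which gives finiteness for the innermost and outermost flows, can fail for other flows \cite{HMW26}.

Two questions are left open here. We do not prove that the forward tangent flow in the corollaries is always unique. This follows from Theorem \ref{thm:main} if the rate in iii) holds and one of the expanders is smooth, or if the cone has only countably many expanders. Also, for $n\ge3$ we do not exclude singular expanders.

Our starting point is the idea of Schulze \cite{Sch14} to apply Simon's inequality \cite{Sim83} to a monotone Gaussian integral, and to propagate closeness by an extension lemma. Forward in time the Gaussian weight grows, so that the slightest deviation from a cone can make the relative entropy infinite. In Section \ref{sec:ends} we truncate it at the radius where this deviation becomes visible, and renormalise it against a model end which moves with the scale. A scale-dependent truncation is used for shrinkers in \cite{CM15,CS21}. In Section \ref{sec:conv} the {\L}ojasiewicz--Simon inequality is used in three ways. It gives uniqueness in case iii), with error terms handled as in \cite{HT01}. It replaces Sard's theorem in case ii), in an argument familiar from asymptotically autonomous dynamics \cite{Ben99}. Finally, its backward version from \cite{CS21} verifies condition i) in Corollary \ref{cor:all}.

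\section{Model ends and almost monotonicity}\label{sec:ends}

We use two standard facts. A sequence of flows with uniformly bounded area ratios has a subsequence which converges, as Radon measures at every time, to an integral Brakke flow \cite[7.1]{Ilm94}. Where the limit is smooth with multiplicity one, the convergence is locally smooth \cite{Bra78,KT14}; see also \cite[Lemma 2.1]{Sch14}. We call the second fact \emph{local regularity}.

Let $\nu_\tau$ be the dilate of $\mu_{e^\tau}$ by the factor $e^{-\tau/2}$, and put
$$\rho=e^{|x|^2/4},\qquad\varphi=\vec H-\frac{x^\perp}{2}.$$
For $0\le f\in C_c^2$, Brakke's inequality with the test function $t^{-n/2}(f\rho)(x/\sqrt t)$ and an integration by parts give
\begin{equation}\label{eq:brakke}
\int f\rho\,d\nu_{\tau_2}-\int f\rho\,d\nu_{\tau_1}\le\int_{\tau_1}^{\tau_2}\!\!\int\big(-f|\varphi|^2+\langle\nabla f,\varphi\rangle\big)\rho\,d\nu_\tau\,d\tau .
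\end{equation}
A flow is self-expanding exactly when $\nu_\tau$ is independent of $\tau$.

We fix a small $\kappa\in(0,\frac1{10})$. Constants may depend on $\kappa$, on $\cc$, on the area ratios, and on $\delta$ and the constants in \eqref{eq:con}.

A normal graph over $\cc$ with $|U|/r+|\nabla U|$ small moves by mean curvature if and only if
\begin{equation}\label{eq:graph}
\partial_tU=g^{ij}\nabla_i\nabla_jU+b(x,U,\nabla U).
\end{equation}
Here $g=g(x,U,\nabla U)$ is the induced metric, and the system is invariant under parabolic scaling. Let $W$ be the difference of two solutions, one of which satisfies $r|\nabla^2U|\le C$, or a solution of the linearisation at such a $U$. Then
$$|\partial_tW-g^{ij}\nabla_i\nabla_jW|\le C\big(|\nabla W|/r+|W|/r^2\big).$$
Where $v=|W|$ is positive, its evolution contains the additional term $-(|\nabla W|_g^2-|\nabla v|_g^2)/v$. This absorbs the part of $\nabla W$ orthogonal to $W$, so that
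\begin{equation}\label{eq:sub}
\partial_tv-g^{ij}\nabla_i\nabla_jv\le C\big(|\nabla v|/r+v/r^2\big).
\end{equation}

\begin{lemma}\label{lem:gauss}
Let $\ell\ge1$, and let $U,V$ solve \eqref{eq:graph} on $\{\kappa\ell/8\le r\le2\ell\}\times[0,1]$. Assume that $|U|/r$, $|\nabla U|$, $|V|/r$, $|\nabla V|$ are sufficiently small, that $r|\nabla^2U|\le C$, and that $|U-V|\le\varepsilon\ell$ at $t=0$. Then
$$|U-V|(x,1)\le C\ell\big(\varepsilon+\rho(x)^{\kappa/2-1}\big)\qquad\text{for }|x|=\ell .$$
\end{lemma}

\begin{proof}
Scale so that $\ell$ becomes $1$ and the final time becomes $\ell^{-2}$. We may assume $\varepsilon>0$ and $g^{rr}\le1+\kappa/8$. Let $4\gamma=1-\kappa/4$, let $d$ be one of $r-\kappa/8$ and $2-r$, and let $E=\exp(-\gamma d^2/t)$. Then
$$\partial_tE-g^{ij}\nabla_i\nabla_jE-C|\nabla E|\ge\Big(\gamma(1-4\gamma g^{rr})\frac{d^2}{t^2}-C\frac dt\Big)E\ge-CE .$$
Call the two resulting functions $E_1,E_2$. For large $K$ the function $e^{Kt}(2\varepsilon+KE_1+KE_2)$ is a strict supersolution of \eqref{eq:sub}, and it exceeds $|U-V|$ on the parabolic boundary. The claim follows from the maximum principle, because $4\gamma d^2\ge1-\kappa/2$ at $r=1$.
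\end{proof}

Below, $h$ denotes a normal section over $\cc$ which is homogeneous of degree one. We assume that $\|h\|=\sup_{r=1}|h|$ is sufficiently small, and that the derivatives of $h$ on $\{r=1\}$ obey fixed bounds, as provided by \eqref{eq:con}.

\begin{lemma}\label{lem:model}
There are $r_1$ and solutions $V_h$ of \eqref{eq:graph} on $\{r\ge r_1\}\times[0,10]$ with $V_h(\cdot,0)=h$, such that $V_h-h$ and each of its derivatives are $O(1/r)$, uniformly in $h$, and
$$|V_h-V_{h'}|+|\nabla(V_h-V_{h'})|\le Cr\,\|h-h'\|^{1-\kappa/2}.$$
\end{lemma}

\begin{proof}Let $\psi(r)$ vanish near $r=1$ and equal one for $r\ge2$. On $\cc\cap\{r\ge1\}$, which has bounded geometry, consider
$$\partial_tW=g^{ij}\nabla_i\nabla_jW+\psi\,(g^{ij}\nabla_i\nabla_jh+b)$$
with zero initial and boundary values, where $g$ and $b$ are evaluated at $h+W$. The coefficients are uniformly smooth. The last term is $O(1/r)$ with all derivatives, and it vanishes near the boundary, so all compatibility conditions hold.

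The usual contraction argument, in parabolic H\"older spaces with weight $r$, gives a solution on a time interval independent of $h$. It depends in a Lipschitz way on the $C^3$ norm of $h$ on $\{r=1\}$, and Schauder estimates bound its higher derivatives. For $r\ge2$ the section $h+W$ solves \eqref{eq:graph}. A fixed parabolic rescaling gives $V_h$, and interpolation gives $\|h-h'\|_{C^3}\le C\|h-h'\|^{1-\kappa/2}$.
\end{proof}

For a large constant $R_0$, the \emph{model end} $S_h$ is the part of the graph of $V_h(\cdot,1)$ outside $B_{R_0-2}$. It has uniformly bounded geometry. A pair $(R,h)$ with $R\ge R_0+10$ is called \emph{admissible at time $\tau$} if, in $\{R_0<|x|<R+3\}$, the measure $\nu_\tau$ is the multiplicity-one graph of a smooth normal section $w$ over $S_h$, and
\begin{equation}\label{eq:adm}
|w|+|\nabla w|+|\varphi|\le\Lambda\rho^{\kappa-1}.
\end{equation}

\begin{lemma}\label{lem:adm}
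If $R_0$ and $\Lambda$ are large, then $|\varphi|\le\Lambda\rho^{\kappa-1}$ on $S_h$. Moreover, suppose that $\cd_{e^{-\tau/2}}\cm$ is conical over $(1,10R)$, with initial section satisfying $|U_0-h|\le e^{-R^2/4}r$ there. Then $(R,h)$ is admissible at all times in $[\tau-1,\tau+1]$.
\end{lemma}

\begin{proof}
For $|\sigma|\le2$ the measure $\nu_{\tau+\sigma}$ is described by $u(x,\sigma)=e^{-\sigma/2}U(e^{\sigma/2}x,e^\sigma)$. This is the value at time one of a parabolic dilate of $U$, whose initial values also differ from $h$ by at most $e^{-R^2/4}r$. For large $R_0$, Lemma \ref{lem:gauss} applies to this dilate and $V_h$, and gives
$$|u(x,\sigma)-V_h(x,1)|\le Cr\rho(x)^{\kappa/2-1}\qquad\text{for }R_0/2\le r\le R+5 .$$
All derivatives of $u-V_h(\cdot,1)$ in $(x,\sigma)$ grow at most polynomially in $r$. By interpolation on unit cubes, the difference and its first derivatives are bounded by $C\rho(x)^{3\kappa/4-1}$ for $|\sigma|\le1$.

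Since $|V_h|/r$ is small, evaluating $\rho$ on the graph instead of the cone costs only a small power of $\rho$. Rewriting the surface as a normal graph over $S_h$, and noting that $\varphi$ is the normal part of $\partial_\sigma u$, we get \eqref{eq:adm}. The same argument with $U=V_h$ gives the estimate on $S_h$.
\end{proof}

In particular $x^\perp=2\vec H-2\varphi$ is bounded on $S_h$. Fix a smooth nonincreasing $\zeta$ with $\zeta=1$ on $(-\infty,0]$ and $\zeta=0$ on $[1,\infty)$. Let $\pi$ be the nearest point projection onto $S_h$. Choose $\chi=\chi_{R,h}$ with values in $[0,1]$ and uniformly bounded $C^2$ norm, equal to one on $B_{R-1}$ and to zero outside $B_{R+2}$, such that
$$\chi(x)=\zeta(|\pi(x)|-R)\qquad\text{if }|x|\ge R_0\text{ and }\operatorname{dist}(x,S_h)\le\tfrac14 .$$
With $\vartheta(x)=1-\zeta(|x|-R_0)$ we define
$$\ce_{R,h}(\nu)=\int\chi\rho\,d\nu-\int_{S_h}\chi\vartheta\rho,\qquad\eta(R)=e^{-(1-3\kappa)R^2/4}.$$

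The cutoff is constant along the normal fibres of $S_h$, and this makes all truncation errors quadratic. To see this, let $N$ be a surface with bounded geometry and bounded $x^\perp$, and let $w$ be a small normal section over $N$. The measure $\rho\,d\mathcal H^n$ on the graph of $w$ pulls back to $(1+e)\rho\,d\mathcal H^n$ on $N$, where, with $A^w=\langle A,w\rangle$,
\begin{equation}\label{eq:e}
\begin{split}
e(x,w,\nabla w)&=\exp\Big(\frac{\langle x^\perp,w\rangle}{2}+\frac{|w|^2}{4}\Big)\det\big((I-A^w)^2+\nabla w^T\nabla w\big)^{1/2}-1\\
&=-\langle\varphi_N,w\rangle+O(|w|^2+|\nabla w|^2).
\end{split}
\end{equation}
Suppose that $N$ and the graph both satisfy \eqref{eq:adm} over $S_h$, possibly with a larger constant. Then $|w|+|\nabla w|\le C\rho^{\kappa-1}$. The component of $\nabla\chi$ normal to $N$ is also $O(\rho^{\kappa-1})$, since $\nabla\chi$ is orthogonal to the fibres of $\pi$. Therefore
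\begin{equation}\label{eq:tail}
\big(|e|+|\chi(x+w)-\chi(x)|\big)\rho\le C\rho^{2\kappa-1},\qquad\int_{N\setminus B_{R-6}}\rho^{2\kappa-1}\le C\eta(R).
\end{equation}

\begin{lemma}\label{lem:mono}
Let $(R,h)$ be admissible at time $\tau$.
\begin{itemize}
\item[a)] If $R'\ge R$ and $(R',h)$ is admissible, then $|\ce_{R,h}(\nu_\tau)-\ce_{R',h}(\nu_\tau)|\le C\eta(R)$. In particular $|\ce_{R,h}(\nu_\tau)|\le C$.
\item[b)] If $(R,h')$ is admissible and $\|h-h'\|\le e^{-R^2/4}$, then $|\ce_{R,h}(\nu_\tau)-\ce_{R,h'}(\nu_\tau)|\le C\eta(R)$.
\item[c)] Let $(R,h)$ be admissible throughout $[\tau_1,\tau_2]$, where $\tau_2-\tau_1\le1$. Put
$$D^2=\int_{\tau_1}^{\tau_2}\!\!\int\chi|\varphi|^2\rho\,d\nu_\tau\,d\tau,\qquad\Delta=\ce_{R,h}(\nu_{\tau_1})-\ce_{R,h}(\nu_{\tau_2})+C\eta(R).$$
Then $D^2\le\Delta$, and $|\nu_{\tau_2}(f)-\nu_{\tau_1}(f)|\le C_f(\Delta+D)$ for $f\in C_c^2(B_{R-1})$.
\end{itemize}
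\end{lemma}

\begin{proof}
In a) the difference is $\int_{S_h}(\chi_{R,h}-\chi_{R',h})e\rho$, so \eqref{eq:tail} applies. The uniform bound follows by comparing with the radius $R_0+10$ and using the area ratios.

For b) write $S,\chi$ and $S',\chi'$ for the objects belonging to $h$ and $h'$. The difference equals
$$\Big(\int(\chi-\chi')\rho\,d\nu_\tau-\int_{S'}(\chi-\chi')\rho\Big)+\Big(\int_{S'}\chi\vartheta\rho-\int_S\chi\vartheta\rho\Big).$$
By Lemma \ref{lem:model}, in $B_{R+3}$ the end $S'$ is the graph over $S$ of a section $w'$ with
$$|w'|+|\nabla w'|\le\min\big\{CRe^{-(1-\kappa/2)R^2/4},\ C\rho^{\kappa-1}\big\}.$$
Thus \eqref{eq:tail} holds on $N=S'$ for both cutoffs, and the first bracket is $O(\eta(R))$. By \eqref{eq:e}, the second bracket is at most
$$CRe^{-(1-\kappa/2)R^2/4}\Big(1+\int_{S\cap B_{R+2}}\rho^\kappa\Big)\le C\eta(R).$$

For c), note that $|\langle\nabla\chi,\varphi\rangle|\rho\le C\rho^{2\kappa-1}$ on the support of $\nu_\tau$, and that this term vanishes in $B_{R-1}$. Hence \eqref{eq:brakke} with the test function $\chi$ gives $D^2\le\Delta$. If $\tilde f\in C_c^2(B_{R-1})$ and $|\tilde f|\le1$, we may also use the test functions $\chi\pm\tilde f\ge0$. They give
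$$\pm\big(\nu_{\tau_2}(\tilde f\rho)-\nu_{\tau_1}(\tilde f\rho)\big)\le\Delta+\int_{\tau_1}^{\tau_2}\!\!\int|\nabla\tilde f||\varphi|\rho\le\Delta+C_{\tilde f}D .$$
Take for $\tilde f$ a multiple of $f/\rho$.
\end{proof}

Under the assumptions of Theorem \ref{thm:main}, the Arzel\`a--Ascoli theorem gives the following property.
\begin{itemize}
\item[(H)] All tangent flows are conical over $(0,\infty)$, with common constants and with $U_0=0$.
\end{itemize}
For a tangent flow, Lemma \ref{lem:adm} then shows that every pair $(R,0)$ is admissible at every time. So $\ce=\lim_{R\to\infty}\ce_{R,0}$ exists on its slices, and $|\ce-\ce_{R,0}|\le C\eta(R)$. If the tangent flow is self-expanding, Lemma \ref{lem:mono} c) with $R\to\infty$ confirms that $\varphi=0$.

To treat both settings together, let $\iota=-1$ for a conical singularity and $\iota=1$ for a conical end. Write $\nu^s=\nu_{\iota s}$, so that we always study $s\to\infty$. In each case of the theorem we will choose pairs $(R_j,h_j)$, for large integers $j$, such that
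\begin{equation}\label{eq:seq}
R_j\to\infty,\qquad(R_j,h_j)\text{ is admissible for }s\in[j,j+1],\qquad\|h_j-h_{j+1}\|\le e^{-R_j^2/4}.
\end{equation}
Given such pairs, set
$$G_j(s)=\iota\,\ce_{R_j,h_j}(\nu^s),\qquad e_j=G_j(j),\qquad d_j^2=\int_j^{j+1}\!\!\int\chi_{R_j,h_j}|\varphi|^2\rho\,d\nu^s\,ds,$$
and $\eta_j=\eta(\min\{R_j,R_{j+1}\})$. By Lemma \ref{lem:mono} the $e_j$ are bounded, and $|e_{j+1}-G_j(j+1)|\le C\eta_j$. For either sign of $\iota$, the function $G_j$ is nonincreasing up to an error $C\eta_j$. Hence there is a constant $C_0$ such that, with $\Delta_j=e_j-e_{j+1}+C_0\eta_j$ and for $s\in[j,j+1]$,
\begin{equation}\label{eq:disc}
d_j^2\le\Delta_j,\qquad e_{j+1}\le G_j(s)+C_0\eta_j,\qquad|\nu^s(f)-\nu^j(f)|\le C_f(\Delta_j+d_j).
\end{equation}
The last estimate holds for each $f\in C_c^2$ once $j$ is large.

\begin{lemma}\label{lem:static}
Assume (H) and \eqref{eq:seq}.
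\begin{itemize}
\item[a)] If $e_j$ converges, then all tangent flows are self-expanding, and the corresponding expanders form a compact connected set. This is the case if $\sum\eta_j<\infty$.
\item[b)] Suppose that all $h_j=0$, that $j_i\to\infty$, and that $e_{j_i+m}\to c$ for every $m\in\mathbb Z$. Then a subsequence of $\nu^{j_i}$ converges to an expander $\Sigma$ which generates a tangent flow, and $\iota\ce(\Sigma)=c$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\sum\eta_j<\infty$, then $e_j+C_0\sum_{i\ge j}\eta_i$ is bounded and nonincreasing, so $e_j$ converges. If $e_j$ converges, then $\Delta_j$ and $d_j$ tend to zero. By \eqref{eq:disc}, the oscillation of $\nu^s(f)$ on intervals of any fixed length tends to zero. So every limit of time translates of $\nu^s$ is constant in time. The limit set of a precompact sequence whose steps tend to zero is compact and connected. This proves a).

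In b) the same argument applies on the intervals around $j_i$. The value of $\ce(\Sigma)$ follows from Lemma \ref{lem:mono} a), because $\ce_{R,0}$ is continuous under convergence of measures for fixed $R$.
\end{proof}

\section{Self-similarity and uniqueness}\label{sec:conv}

Let $\Sigma$ be a smooth expander which generates a tangent flow. It has bounded geometry, and $x^\perp=2\vec H$ is bounded together with all its derivatives. Let $H$ be the space of normal sections with $\|v\|_H^2=\int_\Sigma(|v|^2+|\nabla v|^2)\rho<\infty$. For $v\in H$ with small $C^1$ norm, put
$$E(v)=\int_\Sigma e(x,v,\nabla v)\,\rho,$$
with $e$ as in \eqref{eq:e}. The next lemma is an adaptation of Simon's argument \cite{Sim83} to this weight. We give the proof because we need the dual norm on the right.

\begin{lemma}\label{lem:LS}
There are $\theta\in(0,\frac12)$ and $\sigma_0,C>0$ such that $\|v\|_{C^1}+\|v\|_H\le\sigma_0$ implies
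$$|E(v)|^{1-\theta}\le C\|DE(v)\|_{H^*}.$$
\end{lemma}

\begin{proof}
The integrand $e(x,v,p)$ is holomorphic in $(v,p)$ on a ball of fixed size, and depends on $x$ only through the second fundamental form. As $\varphi_\Sigma=0$, it equals $\frac12|p|^2+\frac12\langle Bv,v\rangle$ up to cubic terms, with $B$ bounded and symmetric. Let $q=D^2E(0)$, and let $L=-\Delta-\frac12\nabla_{x^T}+B$ be the associated operator on $L^2_\rho$. If $v_1,v_2\in H$ have $C^1$ norm at most $\sigma$, then
\begin{equation}\label{eq:C2}
|DE(v_1)\psi-DE(v_2)\psi-q(v_1-v_2,\psi)|\le C\sigma\|v_1-v_2\|_H\|\psi\|_H .
\end{equation}
The identity $\operatorname{div}_\Sigma(\rho x^T)=(n+|x|^2/2)\rho$ gives $\int|x|^2|v|^2\rho\le C\|v\|_H^2$. So $H$ embeds compactly in $L^2_\rho$, the kernel $K$ of $L$ is finite dimensional, and $q$ is nondegenerate on $H\cap K^\perp$. Let $\Pi$ be the $L^2_\rho$-orthogonal projection onto $K$. For $g\in L^2_\rho$ let $Tg\in H\cap K^\perp$ solve $LTg=g-\Pi g$.

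Define Banach spaces $X\subset H$ and $Y\subset L^2_\rho$ by the norms
$$\|v\|_X=\|v\|_H+\sup_xe^{|x|^2/10}\|v\|_{C^{2,1/2}(B_1(x))},\qquad\|g\|_Y=\sup_xe^{|x|^2/6}\|g\|_{C^{0,1/2}(B_1(x))}.$$
Schauder estimates on balls of radius $1/(1+|x|)$ show that, for some $m$,
$$\|v\|_{C^{2,1/2}(B_1(x))}\le C(1+|x|)^m\big(\|v\|_{L^2(B_2(x))}+\|Lv\|_{C^{0,1/2}(B_2(x))}\big).$$
Also $\|v\|_{L^2(B_2(x))}\le Ce^{-(|x|-2)^2/8}\|v\|_H$. It follows first that elements of $K$ decay like $e^{-|x|^2/9}$ in $C^{2,1/2}$, and then that $T:Y\to X$ is bounded.

The $L^2_\rho$-gradient of $E$ has the form $Lv+Q(v)$. Here $Q$ is a holomorphic function of $(v,\nabla v,\nabla^2v)$ which vanishes to second order, with coefficients that are $O(1+|x|)$. Since $\frac2{10}>\frac16$, the map $Q$ is analytic from a neighbourhood of $0$ in $X$ to $Y$. The functional $E$ is analytic there as well. By the analytic implicit function theorem, the equation $\Psi=\xi-TQ(\Psi)$ has an analytic solution $\Psi(\xi)\in X$ for small $\xi\in K$, with $\Psi(0)=0$. It satisfies $\Pi\Psi(\xi)=\xi$, and $DE(\Psi(\xi))$ vanishes on $K^\perp$. The finite-dimensional {\L}ojasiewicz inequality for $E\circ\Psi$ gives
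$$|E(\Psi(\xi))|^{1-\theta}\le C|\nabla(E\circ\Psi)(\xi)|\le C\|DE(\Psi(\xi))\|_{H^*}.$$

Given $v$, let $\xi=\Pi v$ and $z=v-\Psi(\xi)\in K^\perp$. Testing \eqref{eq:C2} with $\psi\in K^\perp$ yields $\|z\|_H\le C\|DE(v)\|_{H^*}$ when $\sigma_0$ is small. By \eqref{eq:C2} again, $\|DE\|_{H^*}\le C\|DE(v)\|_{H^*}$ on the segment from $\Psi(\xi)$ to $v$. Hence $|E(v)-E(\Psi(\xi))|\le C\|DE(v)\|_{H^*}^2$, and the lemma follows.
\end{proof}

The inequality remains true if $\theta$ is decreased. We now transfer it to the truncated functional.

\begin{lemma}\label{lem:loc}
There are $R_1,\sigma_1,C>0$ with the following property. Let $R\ge R_1+10$, let $(R,0)$ be admissible at time $\tau$, and let $\nu_\tau$ be, in $B_{R_1}$, a smooth multiplicity-one graph over $\Sigma$ with $C^1$ norm at most $\sigma_1$. Then
$$|\ce_{R,0}(\nu_\tau)-\ce(\Sigma)|^{1-\theta}\le C\Big(\int\chi_{R,0}|\varphi|^2\rho\,d\nu_\tau+\eta(R)\Big)^{1/2}.$$
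\end{lemma}

\begin{proof}
Both $\nu_\tau$ and $\Sigma$ satisfy \eqref{eq:adm} over $S_0$. So in $B_{R+2}$ the measure $\nu_\tau$ is the graph of a section $w$ over $\Sigma$, with $|w|+|\nabla w|\le C\rho^{\kappa-1}$ outside $B_{R_1-1}$. Put $v=\zeta(|x|-R+3)w$. If $R_1$ is large and then $\sigma_1$ is small, Lemma \ref{lem:LS} applies to $v$. By \eqref{eq:tail} with $N=\Sigma$,
$$|\ce_{R,0}(\nu_\tau)-\ce(\Sigma)-E(v)|\le C\eta(R).$$

Split $\psi\in H$ as $\psi_1+\psi_2$, where $\psi_1=\zeta(|x|-R+5)\psi$. Near the support of $\psi_1$ we have $v=w$, so the first variation formula gives
$$|DE(v)\psi_1|=\Big|\int\langle\varphi,\psi_1\rangle\rho\,d\nu_\tau\Big|\le C\Big(\int\chi_{R,0}|\varphi|^2\rho\,d\nu_\tau\Big)^{1/2}\|\psi\|_H .$$
The section $\psi_2$ vanishes in $B_{R-5}$, and outside this ball the $H$-norm of $v$ is at most $C\eta(R)^{1/2}$. Thus $|DE(v)\psi_2|\le C\eta(R)^{1/2}\|\psi\|_H$. Now apply Lemma \ref{lem:LS}.
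\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Case i).} We may assume $\alpha\le1$. Let $\ell_j=e^{\iota j/2}$, and let $h_j$ be the homogeneous section which agrees with $\ell_j^{-1}U_0(\ell_jx)$ on $\{r=1\}$. Define $R_j$ by
$$e^{-R_j^2/4}=\varepsilon_j:=j^{-2}+\int_{|s-j|\le\log j}a(e^{\iota s/2})\,ds .$$
By the Cauchy--Schwarz inequality and the hypothesis,
\begin{equation}\label{eq:dyadic}
\sum_{2^m\le j<2^{m+1}}\varepsilon_j^2\le Cm^2\,2^{-m(1+\alpha)}.
\end{equation}
So $R_j\to\infty$, while $R_j^2\le8\log j$. For large $j$, the radii in $(\ell_j,10R_j\ell_j)$ therefore correspond to values of $s$ with $|s-j|\le\log j$. Integrating $|\partial_r(U_0/r)|\le a(r)/r$ along rays, we find that the initial section of $\cd_{1/\ell_j}\cm$ differs from $h_j$ by at most $\varepsilon_jr$ on $(1,10R_j)$, and that $\|h_j-h_{j+1}\|\le\varepsilon_j$. By Lemma \ref{lem:adm}, \eqref{eq:seq} holds.

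Choose $\kappa$ so that $\gamma=1-3\kappa$ satisfies $\gamma(1+\alpha/2)>1$. H\"older's inequality and \eqref{eq:dyadic} give
$$\sum_j\eta_j\le2\sum_j\varepsilon_j^\gamma\le C\sum_mm^\gamma\,2^{m(1-\gamma(1+\alpha/2))}<\infty .$$
Lemma \ref{lem:static} a) now applies.

\medskip
\emph{Case ii).} Here we use only (H) and the smoothness assumption. By compactness and local regularity, after doubling $\Lambda$, each fixed pair $(R,0)$ is admissible for $\nu^s$ once $s$ is large. So \eqref{eq:seq} holds with $h_j=0$ if $R_j\to\infty$ slowly enough. By \eqref{eq:disc},
$$\limsup_{j\to\infty}\,(e_{j+1}-e_j)\le0 .$$

Suppose that $e_j$ does not converge, and let $\liminf e_j<c<c'<\limsup e_j$. There are indices $p_i<q_i$ with $p_i\to\infty$ such that
$$e_{p_i}\le c,\qquad e_j>c\ \text{ for }p_i<j\le q_i,\qquad e_{q_i}\ge c'.$$
Since the upward steps tend to zero, $q_i-p_i\to\infty$, and $e_{p_i+m}\to c$ for each $m\ge0$. If $m_i\to\infty$ slowly enough, then Lemma \ref{lem:static} b) applies to $j_i=p_i+m_i$. It yields an expander $\Sigma_c$ with $\iota\ce(\Sigma_c)=c$, which generates a tangent flow and is therefore smooth.

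This can be done for every $c$ in an interval. The $\Sigma_c$ thus form an uncountable subset of a separable metric space of measures. Hence there are $c$ and $c_i\ne c$ with $\Sigma_{c_i}\to\Sigma_c$. The convergence is locally smooth, by local regularity. For large $i$ we may apply Lemma \ref{lem:loc} to $\Sigma=\Sigma_c$ and $\nu_\tau=\Sigma_{c_i}$. Letting $R\to\infty$ gives $\ce(\Sigma_{c_i})=\ce(\Sigma_c)$, a contradiction. So $e_j$ converges, and Lemma \ref{lem:static} a) applies.

\medskip
\emph{Case iii).} Choose $\kappa$ so that $2b:=(1-\kappa)(1-3\kappa)\beta>2$. Let $h_j=0$ and $e^{-R_j^2/4}=j^{-(1-\kappa)\beta}$. On the radii in $(\ell_j,10R_j\ell_j)$ we have $\omega\le Cj^{-\beta}$. So \eqref{eq:seq} holds by Lemma \ref{lem:adm}, and $\eta_j=j^{-2b}$ is summable. By Lemma \ref{lem:static} a), $e_j$ converges and all tangent flows are self-expanding.

Assume that a smooth expander $\Sigma$ occurs. By \eqref{eq:disc}, $\nu^j\to\Sigma$ along a sequence of integers, and by Lemma \ref{lem:static} b), $e_j\to c=\iota\ce(\Sigma)$.

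We first establish the analogue of the extension lemma in \cite{Sch14}. There are $f_1,\dots,f_m\in C_c^2$ and $\varepsilon_0>0$ such that, if $j$ is large and
\begin{equation}\label{eq:close}
\max_i|\nu^j(f_i)-\Sigma(f_i)|\le\varepsilon_0,
\end{equation}
then $\nu^s$ satisfies the hypotheses of Lemma \ref{lem:loc} for all $s\in[j,j+1]$. Otherwise, using a countable dense family of test functions, we would find $j_i\to\infty$ with $\nu^{j_i}\to\Sigma$ for which the conclusion fails. The associated tangent flow is self-expanding, so it is the one generated by $\Sigma$. This contradicts local regularity.

For a large constant $K$ put
$$F_j=e_j-c+Kj^{1-2b},\qquad p_j=d_j+j^{-b}.$$
Then $F_j\to0$, and
\begin{equation}\label{eq:F1}
F_j-F_{j+1}\ge\Delta_j+j^{-2b}\ge\tfrac12p_j^2 .
\end{equation}
In particular $0<F_j\le1$ for large $j$. As $b>1$, we may decrease $\theta$ so that $(2b-1)(1-\theta)\ge b$.

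Suppose that \eqref{eq:close} holds at $j$. Choose $s\in[j,j+1]$ with $\int\chi_{R_j,0}|\varphi|^2\rho\,d\nu^s\le d_j^2$. Lemma \ref{lem:loc} gives $|G_j(s)-c|^{1-\theta}\le Cp_j$, and \eqref{eq:disc} gives $F_{j+1}\le G_j(s)-c+Cj^{1-2b}$. Hence $F_{j+1}^{1-\theta}\le Cp_j$. If $F_{j+1}\ge F_j/2$, then by concavity and \eqref{eq:F1},
$$F_j^\theta-F_{j+1}^\theta\ge\theta F_j^{\theta-1}(F_j-F_{j+1})\ge p_j/C .$$
If $F_{j+1}<F_j/2$, then $F_j^\theta-F_{j+1}^\theta\ge F_j^{1/2}/C\ge p_j/C$ as well. Therefore, as long as \eqref{eq:close} holds for $j_0\le j<J$,
\begin{equation}\label{eq:length}
\sum_{j=j_0}^{J-1}(\Delta_j+d_j)\le CF_{j_0}^\theta .
\end{equation}

Choose a large $j_0$ at which \eqref{eq:close} holds with $\varepsilon_0/2$. By \eqref{eq:disc} and \eqref{eq:length}, and since $F_{j_0}$ is small, \eqref{eq:close} then holds at $J$ too. By induction it holds for all $j\ge j_0$, so $\sum(\Delta_j+d_j)<\infty$. Now \eqref{eq:disc} shows that $\nu^s(f)$ converges for every $f\in C_c^2$. The limit is $\Sigma$, and the convergence is locally smooth by local regularity.
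\end{proof}

For the corollaries we take $X_0=(0,0)$ and use the following observation. Consider unit-regular flows which, for $t<0$, agree with or converge to $\sqrt{-t}\,\Sigma_-$, where $\Sigma_-$ is a smooth shrinker. Let $y\ne0$ lie on the asymptotic cone of a conical end of $\Sigma_-$, and suppose that no other end approaches $y$. The Gaussian density ratios centred near $(y,0)$, measured at a suitable fixed negative time, are close to one. By White's regularity theorem for unit-regular flows \cite{Whi05,SW20}, the flows are smooth in a fixed neighbourhood of $(y,0)$, including positive times, with uniform bounds. In a smaller neighbourhood they are graphs over the cone. We also recall that if a flow has no mass in a ball at some time, then it has none in the concentric ball shrinking by mean curvature.

\begin{proof}[Proof of Corollary \ref{cor:all}]
We use two results of Chodosh and Schulze. The backward tangent flow $\sqrt{-t}\,\Sigma_-$ is unique \cite[Theorem 1.1]{CS21}. Moreover, integrating their {\L}ojasiewicz inequality \cite[Sections 8 and 9]{CS21} shows that the Gaussian density ratio $\Theta(s)$ centred at $X_0$, measured at time $-e^{-s}$, satisfies
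\begin{equation}\label{eq:rate}
\Theta(s)-\Theta(\infty)\le Cs^{-1-\alpha}
\end{equation}
for some $\alpha>0$.

Let $\cc$ be the asymptotic cone of $\Sigma_-$. Apply the observation above to $\cd_\lambda\cm$ for all large $\lambda$. It shows that in a region $\{0<|x|\le r_0,\ |t|\le\delta|x|^2\}$ the flow is the graph of a section $U$ satisfying \eqref{eq:con}, and that $\omega(r)\to0$. So the flow starts from a conical singularity at time zero. It remains to verify condition i).

The section $Z=r\partial_rU+2t\partial_tU-U$ is the derivative of $U$ under parabolic scaling. It solves the linearisation of \eqref{eq:graph}, so $v=|Z|$ satisfies \eqref{eq:sub}. We have $v\le Cr$, and $a(r)=\sup_{|x|=r}v(x,0)/r$. The component of $Z$ normal to the flow is $2t\vec H-x^\perp$, and its length is comparable to $v$.

For $p\in\{\frac12,\frac32\}$ consider
$$B_p=r^p(2+Kt/r^2)\qquad\text{on }P=\{0<r\le r_0,\ -r^2/K\le t\le0\}.$$
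Here $r^p\le B_p\le2r^p$ and $\partial_tB_p=Kr^{p-2}$. The other terms in \eqref{eq:sub} are bounded by $Cr^{p-2}$, with $C$ independent of $K$. We fix $K\ge2/\delta$ so large that both $B_p$ are strict supersolutions.

For a fixed large $m$, put $\delta_i^2=\Theta(i-m)-\Theta(i+m)$. Consider the part of $\{t=-r^2/K\}$ on which $e^{-(i+1)/2}\le r\le e^{-i/2}$. On a parabolic neighbourhood of this set, of size comparable to $r$, the rescaled backward heat kernel is bounded below. Huisken's formula therefore bounds the mean square of $Z/r$ there by $C\delta_i^2$. Interior estimates for the linear system give $v\le C\delta_ir$ on the set itself.

Let $e^{-(j+1)/2}\le\ell\le e^{-j/2}$ and $B=\ell^{1/2}B_{1/2}+\ell^{-1/2}B_{3/2}$. The quotient $v/B$ tends to zero at the vertex. By the maximum principle, it is bounded on $P$ by its supremum over $\{t=-r^2/K\}\cup\{r=r_0\}$. Evaluating at $r=\ell$ and $t=0$, we obtain
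$$a(\ell)\le C\sup_i\delta_ie^{-|i-j|/4}+Ce^{-j/4}.$$
By \eqref{eq:rate} we have $\sum_{i\ge j}\delta_i^2\le Cj^{-1-\alpha}$. Squaring the last estimate and summing over $j$ therefore gives
$$\int_0^ra(\ell)^2\,\frac{d\ell}{\ell}\le C|\log r|^{-1-\alpha}.$$
Theorem \ref{thm:main} i) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:R3}]
By \cite[Theorem 1.2]{BK23}, every tangent flow at $X_0$ is almost regular. It is thus unit-regular, and smooth with multiplicity one at almost every time. In particular, a self-expanding forward part is smooth.

By assumption all tangent flows agree for $t<0$ with one flow $\sqrt{-t}\,\Sigma_-$. By \cite[Theorem 1.10]{BK23}, which builds on \cite{Wan16}, $\Sigma_-$ has finitely many ends. Each is smoothly asymptotic either to a cone over an embedded closed curve or to a round cylinder, and these cones and the rays along the cylinders are disjoint. Let $\cc$ be the union of the cones.

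The area of the cylindrical ends of $\sqrt{-t}\,\Sigma_-$ tends to zero locally as $t\nearrow0$. So at time zero the tangent flows have no mass away from $\cc$. If $\cc$ is empty, they vanish for $t>0$. Otherwise, apply the observation above near $\cc\cap\partial B_1$, and use shrinking balls at the remaining points of $\partial B_1$. Since the set of tangent flows is invariant under parabolic scaling, this gives (H). Case ii) of Theorem \ref{thm:main}, whose proof used only (H) and smoothness, shows that every forward tangent flow is a smooth self-expanding flow.

Consequently, away from $(0,0)$, every tangent flow is smooth with multiplicity one, except at time zero on the rays of the cylindrical ends. There its Gaussian density is that of the cylinder. On the other hand, there is a universal $\varepsilon>0$ such that the density at every nongeneric singular point exceeds that of the cylinder by at least $\varepsilon$ \cite{BW17}. Suppose that other nongeneric points converged to $X_0$. Rescale them to lie on $\{|x|+|t|^{1/2}=1\}$ and pass to a tangent flow. This contradicts the upper semicontinuity of the density.

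Finally, if $\Sigma_-$ is asymptotically conical, then every tangent flow is smooth with multiplicity one away from $(0,0)$. By compactness and local regularity, the flows $\cd_\lambda\cm$ are smooth near $\{|x|+|t|^{1/2}=1\}$ for all large $\lambda$, with uniformly bounded curvature. Scaling back gives the last assertion.
\end{proof}

\end{document}
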